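# ON THE RIGIDITY OF MINIMAL SURFACES WITH SCHERK ENDS

Claude

*Autonomous unpublished manuscript*

## Introduction

Throughout, $N=\mathbb R^3/\Gamma$, where $\Gamma$ is a discrete group of translations of rank 1 or 2. Thus $N$ is $\mathbb R^2\times S^1$ or $T^2\times\mathbb R$. By a *surface* we mean a connected, orientable, non-flat, properly embedded minimal surface of finite topology in $N$ whose ends are of Scherk type, that is, asymptotic to flat half-cylinders. In $T^2\times\mathbb R$ the condition on the ends is automatic [MR1]. We ask how far a surface is determined by its genus and the directions of its ends.

The answer can be read off when the surfaces are classified: in genus 0 ([LM], [PT]), for doubly periodic tori with parallel ends [PRT], and for singly periodic surfaces with four ends [MW]. Otherwise the local theory assumes that the surface is *non-degenerate*, meaning that its bounded Jacobi fields all come from translations (see [HT]). As far as we know, it has remained open whether a degenerate surface can move while its ends keep their directions, and whether the moduli spaces can exceed their expected dimension. We show that neither happens.

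**Theorem** *Given $N$, $g$, $r$ and $\ell>0$, there is an integer $\nu$ with the following property. For any $r$ flat half-cylinders in $N$ of circumference at most $\ell$, there are, up to translation, at most $\nu$ surfaces of genus $g$ with $r$ ends asymptotic to translates of these half-cylinders.*

In particular, a deformation which preserves the directions of the ends consists of translations. For the moduli spaces we obtain:

**Corollary** *(a) In $\mathbb R^2\times S^1$ the surfaces of genus $g$ with $r$ ends depend, up to congruence, on at most $r-3$ parameters.*

*(b) In a given $T^2\times\mathbb R$, consider up to translation the surfaces of genus $g$ with $r$ ends of circumference at most $\ell$. Those whose ends are all parallel depend on at most one parameter, and the others are finite in number.*

The first step of the proof does not need embeddedness.

**Proposition** *Along a real analytic family of branched minimal immersions with Scherk ends of fixed directions and with fixed periods, the flux of every cycle is constant.*

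Such families are therefore parametrized by complex analytic sets. For embedded surfaces we prove that these sets are algebraic, and then that they contain no curve, by an intersection computation on $\overline M_{g,r}$.

There are five sections. In §1 we set up the Weierstrass data. The Proposition is proved in §2, using the Ax–Schanuel theorem for periods. In §3 we bound the periods of embedded surfaces, and in §4 we prove the Theorem. The Corollary and some examples are in §5.

## 1. Weierstrass data

By [MR1] and [MR2], a surface $M$ of genus $g$ with $r$ ends is conformally $C\setminus P$, where $C$ is a compact Riemann surface and $P=p_1+\dots+p_r$. Its inclusion in $N$ is $X=\operatorname{Re}\int\varphi$, where
$$\varphi=(\varphi_1,\varphi_2,\varphi_3)\in H^0(\omega_C(P))^3,\qquad \varphi_1^2+\varphi_2^2+\varphi_3^2=0, \tag{1}$$
and the $\varphi_i$ generate $\omega_C(P)$. The absolute total curvature is $2\pi(2g-2+r)>0$. The real and imaginary parts of $\int_\gamma\varphi$ are the *period* and the *flux* of the cycle $\gamma$.

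Let $R_j=\alpha-i\beta$ be the residue of $\varphi$ at $p_j$. Then $|\alpha|=|\beta|\ne0$, $\alpha\cdot\beta=0$, and
$$X=X_0+\alpha\log|z|+\beta\arg z+O(|z|).$$
The end is a multigraph over a flat half-cylinder. Its sheets are disjoint, hence ordered, so there is only one. The half-cylinder, up to translation, therefore determines $R_j$ up to conjugation, and $|R_j|$ is at most its circumference.

Fix $N,g,r,\ell$. Let $\mathcal M$ be the fine moduli space of smooth $r$-pointed curves of genus $g$ with a level 3 structure. Let $\mathcal W\to\mathcal M$ be the quasi-projective variety of triples $(C,P,\varphi)$ satisfying (1). Put
$$V=H^1(C\setminus P,\mathbb C)\supset H=H^1(C,\mathbb C).$$
Then $F^1V=H^0(\omega_C(P))$ and $V=F^1V\oplus H^{0,1}$. In a local flat trivialization, the class $[\varphi]\in V^3$ is a holomorphic function on $\mathcal W$.

We consider two subsets $\mathcal E\subset\mathcal S\subset\mathcal W$. The set $\mathcal S$ is defined by
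$$\operatorname{Re}[\varphi]\in H^1(C\setminus P,\Gamma),\qquad 0<|R_j|\le\ell ,$$
and $\mathcal E$ consists of the points of $\mathcal S$ for which $X$ is a proper embedding. A point of $\mathcal E$ determines a surface up to translation. A subscript $R$ means that the residues $R=(R_1,\dots,R_r)$ are fixed.

The preimage $\tilde M\subset\mathbb R^3$ of a surface is connected, by the strong half-space theorem [HM]. So the regular neighbourhood theorem of [MR3] applies to it and gives:

**1.1 Theorem** *If the Gauss curvature of a surface is at least $-\varepsilon^{-2}$, then its normal exponential map embeds the bundle of normal vectors of length $<\varepsilon$.*

On $H^3$ we use the symplectic form $Q(a,b)=\sum_i\int_C a_i\wedge b_i$.

**1.2 Lemma** *Let $Z\subset\mathcal W_R$ be a complex manifold. At each point of $Z$, the image of the differential of $[\varphi]$ is a $Q$-isotropic subspace of $H^3$.*

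**Proof.** Trivialize the family of curves locally in the $C^\infty$ sense, preserving a holomorphic coordinate near each $p_j$. Let $\partial,\partial'$ be real coordinate vector fields on $Z$. Since the residues are fixed, $\partial\varphi$ is a smooth closed form on all of $C$, and it represents $\partial[\varphi]$.

Locally $\varphi=f e$, where $e$ is a $(1,0)$-coframe depending smoothly on the parameters and $f\cdot f=0$. Hence
$$\sum_i\varphi_i\wedge\partial\varphi_i=(f\cdot f)\,e\wedge\partial e=0 .$$
Apply $\partial'$, and subtract the same identity with $\partial$ and $\partial'$ exchanged. This gives $\sum_i\partial'\varphi_i\wedge\partial\varphi_i=0$, which we integrate over $C$. *qed*

*Remark.* Lagrangian properties of this kind were found in [PR] for surfaces of finite total curvature and in [E] for surfaces in tori.

## 2. The flux along a deformation

Let $\mathbb V$ be an admissible graded-polarizable variation of integral mixed Hodge structures on a smooth connected algebraic variety $Z$, with base point $z_0$. Let $G$ be the identity component of the Zariski closure of its monodromy group, and $\mathfrak g$ its complex Lie algebra.

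Parallel transport defines a leaf $\Sigma$ in the algebraic bundle of isomorphisms $\mathbb V_z\to\mathbb V_{z_0}$. The Zariski closure $\Omega$ of $\Sigma$ is a torsor over $Z$ under the full algebraic monodromy group. So it is smooth of dimension $\dim Z+\dim G$. We use the Ax–Schanuel theorem in the following form ([BT], §§1.2 and 3.1; see also [BCFN], Theorem A).

**2.1 Theorem** *Let $W\subset\Omega$ be an irreducible algebraic subvariety and $U$ an irreducible component of $W\cap\Sigma$. If $\dim W-\dim U<\dim G$, then the image of $U$ is not Zariski dense in $Z$.*

Let $Y_z$ be the endomorphism of $\mathbb V_z$ which acts by $p$ on the summand $I^{p,q}$ of Deligne's splitting.

**2.2 Lemma** *In the flat trivialization near $z_0$ we have $Y_z-Y_{z_0}\in\mathfrak g$.*

**Proof.** After a finite étale cover the monodromy lies in $G$. The group $G$ is an extension of a semisimple group by a unipotent one [A], so it has no non-trivial characters. By Chevalley's theorem it is the stabilizer of a vector $\tau$ in a direct sum of tensor spaces.

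By the theorem of the fixed part ([SZ], [A]), the invariant tensors form a constant mixed Hodge substructure. Deligne's splitting is functorial and compatible with tensor operations. Hence $Y_z\tau$ does not depend on $z$, and $Y_z-Y_{z_0}$ annihilates $\tau$. *qed*

The Proposition of the Introduction is the following statement.

**2.3 Proposition** *Let $s\mapsto w(s)$ be a real analytic arc in $\mathcal W_R$ along which $\operatorname{Re}[\varphi]$ is constant. Then $[\varphi]$ is constant along the arc.*

**Proof.** Suppose not. The conjugate variety $\overline{\mathcal W}_R$ carries the conjugate pointed curves and the forms $\bar\varphi$. Let $Z_1$ be the Zariski closure of the arc, and let $Z\subset Z_1\times\overline Z_1$ be the Zariski closure of
$$a(s)=\bigl(w(s),\overline{w(s)}\bigr).$$
Both are irreducible. On $Z$ let $\mathbb V$ be the direct sum of the first cohomologies of the two families of punctured curves. It is admissible, being geometric. The forms on the two factors give an algebraic section $\Phi$ of $(F^1\mathbb V)^3$.

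Replace $Z$ by a smooth Zariski open subset which lies over the smooth loci of $Z_1$ and $\overline Z_1$, and on which $\nabla\Phi$ has constant rank $\rho$. Choose a real $s_0$ such that $z_0=a(s_0)\in Z$ and $d[\varphi]/ds\neq0$ at $s_0$.

A curve and its conjugate have the same underlying space, so $\mathbb V_{z_0}=V\oplus V$. Regard $\Phi$ as a holomorphic map to $V^3\oplus V^3$ near $z_0$, and let $\sigma:V^3\oplus V^3\to V^3$ be the sum. Then $\sigma\Phi(a(s))=2\operatorname{Re}[\varphi]$ is a constant $c$. Let $T$ be the image of $d\Phi$ at $z_0$. We claim that
$$\dim\sigma\bigl(T+\mathfrak g\,\Phi(z_0)\bigr)\ge\rho. \tag{2}$$

Put $Y=Y_{z_0}$. Differentiating $Y_z\Phi=\Phi$ and using 2.2, we find $(1-Y)T\subset\mathfrak g\,\Phi(z_0)$. So $T+\mathfrak g\,\Phi(z_0)$ contains
$$T'=\bigl(T\cap\ker(1-Y)\bigr)\oplus(1-Y)T ,$$
which has dimension $\rho$. It suffices to show that $\sigma$ is injective on $T'$.

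Let $L\subset H^3$ be the image of $d[\varphi]$ on the tangent space of $Z_1$. Then $T\subset L\oplus\bar L$. Let $L'=L\cap(H^{1,0})^3$, and let $L''$ be the projection of $L$ to $(H^{0,1})^3$. By 1.2 we have $Q(L',L'')=0$.

On $H\oplus H$ the operator $Y$ is the Hodge projection onto $H^{1,0}\oplus H^{0,1}$. Hence every element of $T'$ has the form
$$(a_1+b_1,\ \bar a_2+\bar b_2),\qquad a_1,a_2\in L',\quad b_1,b_2\in L''.$$
If $\sigma$ annihilates it, comparison of types gives $\bar a_1=-b_2$ and $\bar a_2=-b_1$. Then $Q(a_1,\bar a_1)=Q(a_2,\bar a_2)=0$. The Hermitian form $iQ(a,\bar a)$ is positive definite on $(H^{1,0})^3$, so all four vectors vanish. This proves (2).

Now consider the morphism $\Omega\to V^3$ which sends an isomorphism $u:\mathbb V_z\to\mathbb V_{z_0}$ to $\sigma(u\Phi(z))$. By (2) its differential has rank at least $\rho$ at the identity of $\mathbb V_{z_0}$. Every component $W$ of the fibre over $c$ through this point therefore satisfies
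$$\dim W\le\dim Z+\dim G-\rho .$$

The arc $a$ extends to a holomorphic disc $\Delta\subset Z$ through $z_0$. On $\Delta$ we have $\sigma\Phi=c$, and $\Phi|_\Delta$ is an immersion near $z_0$. Since $\Phi$ has constant rank, $\Phi^{-1}(\Phi(\Delta))$ is a smooth germ of dimension $\dim Z-\rho+1$ containing $\Delta$. Its lift to $\Sigma$ lies in one of the components $W$, hence in a component $U$ of $W\cap\Sigma$. Then $\dim W-\dim U<\dim G$, while the image of $U$ contains the Zariski dense set $\Delta$. This contradicts 2.1. *qed*

**2.4 Corollary** *$\mathcal S_R$ is a closed complex analytic subset of $\mathcal W_R$, and $[\varphi]$ is locally constant on it.*

**Proof.** Since $\Gamma$ is discrete, $\mathcal S_R$ is closed, and near a point $w$ it is defined by $\operatorname{Re}[\varphi]=\operatorname{Re}[\varphi](w)$. By 2.3 and the curve selection lemma, $w$ is not in the closure of the semianalytic subset of $\mathcal S_R$ where $[\varphi]\ne[\varphi](w)$. So $\mathcal S_R$ is defined near $w$ by the holomorphic equation $[\varphi]=[\varphi](w)$. *qed*

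*Remark.* The use of Ax–Schanuel theorems to control real period maps goes back to the work [ACZ] on the Betti map.

## 3. Bounds for the periods

The bundle with fibres $H^0(\omega_C(P))$ extends to the compact moduli stack of stable pointed curves. Fix a continuous norm $\|\cdot\|$ on this extension.

Suppose $\eta\in H^0(\omega_C(P))$ has purely imaginary integrals over all cycles. Its residues are then real. We write $f(\eta)$ for $2\pi$ times the sum of the positive ones. The function $v=\operatorname{Re}\int\eta$ has flux $f(\eta)$ through each regular level, so the coarea formula gives
$$\int_{a<v<b}|\nabla v|^2=(b-a)f(\eta). \tag{3}$$
The next lemma also follows from [GKN].

**3.1 Lemma** *For such forms $\|\eta\|=O(f(\eta))$, uniformly in $(C,P)$.*

**Proof.** Otherwise there are forms $\eta_k$ with $\|\eta_k\|=1$ and $f(\eta_k)\to0$ which converge to a non-zero form on a stable curve. Take a small disc, away from nodes and marked points, on which the limit is non-zero. There the functions $v_k$ have bounded oscillation and Dirichlet integral bounded below. This contradicts (3). *qed*

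If $\Gamma$ has rank 1 we take it vertical, and 3.1 applies to $\varphi_1$ and $\varphi_2$.

If $\Gamma$ has rank 2 we take it horizontal, with basis $e_1,e_2$, and 3.1 applies to $\varphi_3$. In this case we write points of $\mathbb R^3$ as $(x,x_3)$ and put
$$f=f(\varphi_3),\qquad \Pi=\{s_1e_1+s_2e_2:\ |s_1|,|s_2|\le1\}.$$
On $\mathcal E$ the number $f$ is bounded. It is positive, because $x_3\to\pm\infty$ on each end by properness.

**3.2 Lemma** *Let $\Gamma$ have rank 2. There is $c>0$ with the following property. If $M$ belongs to $\mathcal E$ and $\tilde M$ contains the graph of a smooth function $u$ over a translate of $\Pi$, then $\max u-\min u\ge cf$.*

**Proof.** We may assume that $u$ is defined on $\Pi$ and that $\delta=\max u-\min u\le1$. Since $\tilde M$ is embedded and $\Gamma$-invariant, each difference $u(x-e_i)-u(x)$ vanishes everywhere or nowhere on its domain. In particular it does not change sign. Add a small positive constant to $u$, so that its graph becomes disjoint from $\tilde M$. Let $I(x,x_3)$ be 1 if $x_3>u(x)$, and 0 otherwise.

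Choose a smooth non-decreasing function $\theta$ with $\theta(s)=0$ for $s\le0$ and $\theta(s)=1$ for $s\ge1$. Put $b(s)=\theta(s+1)-\theta(s)$ and $\chi(s_1e_1+s_2e_2)=b(s_1)b(s_2)$. The translates of $\chi$ form a partition of unity. Define
$$h(x,x_3)=\sum_{\gamma\in\Gamma}\chi(x+\gamma)\,I(x+\gamma,x_3).$$
This is a smooth function on $M$, equal to 0 below a slab of height $\delta$ and to 1 above it. Locally on $M$ it is the restriction of a function of $x$ alone, whose gradient $\xi$ is uniformly bounded. With $\chi_1=\theta'(s_1)b(s_2)$ we have
$$\xi\cdot e_1=\sum_\gamma\chi_1(x+\gamma)\bigl[I(x+\gamma-e_1,x_3)-I(x+\gamma,x_3)\bigr].$$
So $\xi\cdot e_1$ does not change sign on $M$, and the same holds for $\xi\cdot e_2$. Therefore $A:=\int_M|\xi|=O\bigl(|\int_M\xi|\bigr)$.

Let $n$ be the unit normal and $n'$ its horizontal part. By Green's formula,
$$F=\int_M\nabla h=\int_M\bigl(\xi-(\xi\cdot n')\,n\bigr)$$
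is the total flux through the top ends. It is bounded, and its vertical component is $f$. Since $|n'|=|\nabla x_3|$, formula (3) gives $\int_M|\xi||n'|^2=O(f\delta)$.

The horizontal part of $F$ now shows that $A=O(1)$. The vertical part and the Cauchy–Schwarz inequality give
$$f^2\le A\int_M|\xi||n'|^2=O(f\delta).$$
Hence $f=O(\delta)$. *qed*

**3.3 Proposition** *$\|\varphi\|$ is bounded on $\mathcal E$.*

**Proof.** Suppose $m=\|\varphi\|\to\infty$ along a sequence. We may assume that $\varphi/m$ converges to a non-zero solution $\psi$ of (1) on a stable curve. In rank 1, Lemma 3.1 gives $\psi_1=\psi_2=0$, hence $\psi=0$, a contradiction.

In rank 2 it gives $\psi_3=0$. On a suitable small disc, $\operatorname{Re}\int\psi$ is then an embedding into the horizontal plane. So $\tilde M$ contains a graph over a disc of radius comparable to $m$. By 3.1 the gradient of this graph is $O(f/m)$, which contradicts 3.2. *qed*

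Cover the moduli stack of stable curves by finitely many relatively compact polydiscs in Kuranishi spaces. Over each of them the curves consist of:

- *necks* $\{zz'=t_e,\ |z|,|z'|\le1\}$, where the $t_e$ are among the coordinates;
- discs around the marked points;
- a compact *thick part*, which we trivialize smoothly.

A *sector* is the subset of such a polydisc where each $t_e$ is non-zero and has argument in a given open interval of length $<2\pi$, together with a choice of level structure. Finitely many sectors cover $\mathcal M$. Over a sector, $H_1(C\setminus P,\mathbb Z)$ has a flat basis of loops, each made of fixed arcs in the thick part and of arcs crossing necks with bounded variation of $\arg z$.

**3.4 Proposition** *Over each sector, $\operatorname{Re}[\varphi]$ takes finitely many values on $\mathcal E$.*

**Proof.** As $\Gamma$ is discrete, it suffices to show that every sequence has a subsequence along which the periods of the basic loops are bounded. We may assume that each $|t_e|$ tends to 0 or is bounded below. We add the necks of the second kind to the thick part. By 3.3, arcs in the thick part contribute $O(1)$ to the periods.

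On a remaining neck, 3.3 and the Laurent expansion give $\varphi=(a+O(|z|+|z'|))\,dz/z$, with $a=\alpha-i\beta$ bounded. Thus
$$X=X_0+\alpha\log|z|+\beta\arg z+O(|z|+|z'|). \tag{4}$$
Since $2\pi\beta\in\Gamma$, we may assume that $\beta$ is constant. Evaluating (1) at $|z|=|z'|$ gives $a\cdot a=O(|t|^{1/2})$. Consequently
$$(\alpha\cdot\beta)\log|t|=O(1),\qquad\text{and}\qquad \alpha\log|t|=O(1)\ \text{ if }\beta=0. \tag{5}$$
A crossing contributes $\pm\alpha\log|t|+O(1)$ to a period. In rank 1 the periods and $\beta$ are vertical, and (5) bounds the vertical part of each contribution. This settles that case.

Now let the rank be 2, and put $y=x_3/f$. By 3.1, $y$ has bounded oscillation on each component of the thick part, and on a neck
$$y=y_0+\kappa\log|z|+O(|z|+|z'|),\qquad \kappa=\alpha_3/f .$$

If $\beta\ne0$, then $|\kappa|$ is bounded below. Indeed, suppose $\kappa\to0$ along a subsequence. By (4) the middle of the neck converges, after translation, to a horizontal flat cylinder. Then $\tilde M$ contains a graph over a translate of $\Pi$ on which the oscillation of $y$ tends to 0. This contradicts 3.2.

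For a neck $e$ with $\beta_e\neq0$, let $q_e$ be the horizontal part of $\alpha/\kappa$. If $\beta_e=0$, let $q_e=0$. Then $q_e$ is bounded, and on each lift of the neck to $\mathbb R^3$
$$x=x_0+q_e\,y+\beta_e\arg z+O(1). \tag{6}$$

Choose one value of $y$ on each thick component, and order these values as $y_1\le\dots\le y_m$. By (6), the period of a basic loop is
$$\sum_i(y_{i+1}-y_i)\sum\pm q_e+O(1),$$
where the inner sum runs over its crossings of necks spanning $[y_i,y_{i+1}]$. The loop is closed, so each inner sum has as many plus signs as minus signs. It remains to prove that
$$(y_{i+1}-y_i)(q_e-q_{e'})=O(1) \tag{7}$$
when two distinct necks $e,e'$ span this interval. We may assume that $y_{i+1}-y_i\to\infty$ and that $\beta_e\ne0$.

Let $\lambda$ be a linear form on the horizontal plane with kernel $\mathbb R\beta_e$, and put $\mu=\lambda(x-q_ey)$. By (6) there is a constant $K$ such that each lift of $e$ lies in a region $|\mu-\mu_0|\le K$, where $\mu_0$ runs through a coset of $\lambda(\Gamma)$. For $K$ large, the boundary of each lift lies outside the slab $y_i+K\le y\le y_{i+1}-K$.

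In the coordinates $(x,y)$, such a lift is a bounded perturbation of an affinely parametrized strip crossing the slab. By a degree argument it separates $\{\mu>\mu_0+K\}$ from $\{\mu<\mu_0-K\}$ within the slab. Since $M$ is embedded, the lifts of $e'$ miss all the lifts of $e$. So $\mu$ has bounded oscillation on every path in the slab which lies on a lift of $e'$.

Apply this first to a lifted circle $|z|=\text{const}$ of $e'$ at middle height, and then to an arc of $e'$ crossing the slab. By (6) we get
$$\lambda(\beta_{e'})=0,\qquad (y_{i+1}-y_i)\,\lambda(q_e-q_{e'})=O(1).$$
Thus $\beta_{e'}$ is zero or parallel to $\beta_e$. By (5), both $(y_{i+1}-y_i)\,q_e\cdot\beta_e$ and $(y_{i+1}-y_i)\,q_{e'}\cdot\beta_e$ are bounded. This proves (7). *qed*

From now on *definable* refers to the o-minimal structure $\mathbb R_{\rm an,exp}$ [DM].

**3.5 Corollary** *There is a definable set $\mathcal D$ with $\mathcal E\subset\mathcal D\subset\mathcal S$.*

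**Proof.** The maps from the sectors to $\mathcal M$ are definable. Over a sector the flat coordinates of $[\varphi]$ are definable functions ([BM]; [BT], §2.1). Over each sector impose $0<|R_j|\le\ell$, and require $\operatorname{Re}[\varphi]$ to take one of the finitely many values given by 3.4. Let $\mathcal D$ be the union of the images of these sets in $\mathcal W$. *qed*

*Remark.* Finiteness theorems for integral classes are deduced from definability in a similar way in [BGST].

## 4. The finiteness theorem

The blow-up step in the next proof is a standard use of the flux, as in [MPR].

**4.1 Lemma** *Let $(C_k,P_k,\varphi^k)\in\mathcal E_R$ converge to a triple $(C,P,\varphi)$ with $(C,P)$ stable, possibly smooth. Assume that the fluxes of the vanishing cycles do not depend on $k$. Then the surfaces $M_k$ have uniformly bounded curvature, and $\varphi_1,\varphi_2,\varphi_3$ generate $\omega_C(P)$.*

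**Proof.** Suppose the curvature is unbounded. It tends to 0 on the ends of each $M_k$, so we may rescale $\tilde M_k$ about a point of maximal absolute curvature to make this maximum 1. By 1.1 a subsequence converges smoothly, with multiplicity one, to a non-flat properly embedded minimal surface in $\mathbb R^3$.

Balls of fixed rescaled radius inject into $N$ for large $k$, so the limit has finite total curvature. Its ends are parallel, and each is planar or catenoidal. They are not all planar, by the maximum principle. A catenoidal end contains annuli of arbitrarily large modulus whose core has non-zero flux.

Hence for any $m$, and all large $k$, the surface $M_k$ contains an annulus of modulus $>m$ whose core $\gamma_k$ has non-zero flux tending to 0. If $m$ is large, $\gamma_k$ is homotopic to a curve of very small hyperbolic length. It is then trivial, a loop around a puncture, or a vanishing cycle. Its flux thus lies in a fixed finite set, a contradiction.

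So the curvature of the induced metric $ds_k^2=\frac12\sum_i|\varphi_i^k|^2$ is at least $-K$ for some constant $K$. Write the complete hyperbolic metric of $C_k\setminus P_k$ as $e^{2v}ds_k^2$. The ends of $M_k$ are asymptotically cylindrical, so $v\to-\infty$ there. At a maximum of $v$ we have $0\ge\Delta v\ge e^{2v}-K$. The hyperbolic metric is therefore at most $K\,ds_k^2$.

The hyperbolic metrics converge to that of the complement of the nodes and marked points in $C$ [W], and the inequality passes to the limit. So $\varphi$ has no zero on that complement. On a branch through a node, the hyperbolic length element is comparable to $|dz|/(|z|\log|z|^{-1})$, which is unbounded relative to $|dz|$. So $\varphi$ has non-zero residue there. At the marked points its residues are $R_j\ne0$. *qed*

**4.2 Lemma** *$\mathcal E_R$ is open and closed in $\mathcal S_R$.*

**Proof.** Let $w_0\in\mathcal E_R$, with surface $M$, and let $w\in\mathcal S_R$ be close to $w_0$. Use the trivialization in the proof of 1.2. The periods and residues of $w$ and $w_0$ agree. So, after a translation, $X_w-X_{w_0}$ is a map $M\to\mathbb R^3$ which is uniformly $C^1$-small, including on the ends. The surface $M$ has bounded curvature, hence a regular neighbourhood of fixed width by 1.1. It follows that $X_w$ is a proper embedding.

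Conversely, let $w_k\in\mathcal E_R$ tend to $w\in\mathcal S_R$. There are no vanishing cycles, so 4.1 applies. Thus $X_w$ is an immersion. It is a limit of embeddings with regular neighbourhoods of a fixed width, so it is injective. It is proper because its residues are those of the $w_k$. *qed*

**4.3 Theorem** *The sets $\mathcal E_R$ are finite, of cardinality bounded independently of $R$.*

**Proof.** By 2.4 and 4.2, $\mathcal E_R$ is a closed complex analytic subset of $\mathcal W_R$. By 3.5 and 4.2 it is a union of connected components of $\mathcal D_R$, so it is definable. A closed definable complex analytic subset of a quasi-projective variety is algebraic [PS]. Hence $\mathcal E_R$ is algebraic.

Suppose it has positive dimension, and choose a non-constant morphism $B^0\to\mathcal E_R$ from a smooth connected algebraic curve. After a finite base change, the pointed curves extend to a stable family $(S,P)\to B$ over the smooth completion of $B^0$. By 3.3 the forms $\varphi_i$ extend to sections of $\omega_{S/B}(P)$.

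By 2.4 the fluxes of the vanishing cycles are constant near each point of $B\setminus B^0$. So by 4.1 the three sections generate $\omega_{S/B}(P)$ on every fibre. In view of (1), this line bundle is the pull-back of $\mathcal O(1)$ under a morphism from $S$ to a plane conic. Therefore
$$\deg_B\kappa_1=c_1\bigl(\omega_{S/B}(P)\bigr)^2=0 .$$

The class $\kappa_1$ is ample on $\overline M_{g,r}$ [C], so the map $B^0\to\mathcal M$ is constant. On a fixed pointed curve $\varphi$ is determined by $[\varphi]$, which is constant by 2.4. So $B^0\to\mathcal E_R$ is constant, a contradiction.

Thus $\mathcal E_R$ is finite, and each of its points is a connected component of $\mathcal D_R$. By o-minimality, the number of connected components in a definable family of sets is bounded. *qed*

A choice of $r$ half-cylinders allows at most $2^r$ vectors $R$, by §1. So 4.3 proves the Theorem of the Introduction.

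*Remarks.* (i) The proof gives no explicit value of $\nu$.

(ii) Planar and helicoidal ends in $\mathbb R^2\times S^1$ are not covered. There $\varphi$ has double poles, so $[\varphi]$ need not lie in $(F^1V)^3$, which the proof of 2.3 requires.

## 5. Moduli and examples

Let $\mathcal I\subset\mathcal D$ be the definable set of points which are isolated in their fibre $\mathcal D_R$. The proof of 4.3 shows that $\mathcal E\subset\mathcal I$, and the residue map has finite fibres on $\mathcal I$. So the part of $\mathcal E$ over a semialgebraic set of residues of dimension $d$ lies in a definable set of dimension at most $d$. To prove the Corollary it remains to count residues.

**5.1** Let $N=\mathbb R^2\times S^1$. Every end has the circumference of $S^1$, so $\nu$ depends only on $g$ and $r$. Up to finitely many choices, $R$ is given by the directions of the ends. These are horizontal unit vectors $u_1,\dots,u_r$, with $\sum u_j=0$ by the residue theorem. We have $r\ge3$, since otherwise some horizontal coordinate would be a bounded harmonic function on $M$, hence constant.

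After a rotation we may fix $u_1$. The map $(u_2,\dots,u_r)\mapsto\sum u_j$ is a submersion except at the finitely many points of its zero set where all $u_j=\pm u_1$. So its zero set has dimension at most $r-3$, which proves part (a) of the Corollary. Karcher's saddle towers attain the bound (see [PT]).

**5.2** Let $N=T^2\times\mathbb R$. Disjointness forces the top ends to be parallel to each other, and likewise the bottom ends. Their periods $\pm v_+$ and $\pm v_-$ range over a finite subset of $\Gamma$.

Let $F$ be the total flux through the top ends. Its length is $|v_+|$ times their number, and the total flux through the bottom ends is $-F$. So $F$ determines $R$ up to finitely many choices, and it is orthogonal to both $v_+$ and $v_-$. If $v_+$ and $v_-$ are independent, there are finitely many possibilities for $F$. Otherwise all the ends are parallel and $F$ lies on one of finitely many circles. This proves part (b).

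**5.3** The genus must be bounded in the Theorem. The surfaces of [WW] have arbitrary genus and the same orthogonal ends as Scherk's doubly periodic surface.

**5.4** The sets $\mathcal S_R$ need not be finite. Double covers of a fixed surface, branched at two moving points, form a positive-dimensional family in which the residues, the periods and the fluxes are constant. We do not know whether such a family can consist of unbranched immersions which are not embeddings.
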